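\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OP}{\operatorname}
\newcommand{\Aug}{\operatorname{Aug}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title[Augmentation varieties and Milnor $K$-theory]{Augmentation varieties of Legendrian submanifolds and Milnor $K$-theory}
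\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dimitroglou Rizell and Golovko raised the problem of determining which varieties are augmentation varieties of Legendrian tori. We solve it in every dimension $n\ge2$: a subvariety of $(\C^*)^n$ is the augmentation variety of a Legendrian $n$-torus in $\R^{2n+1}$ if and only if it is defined over $\Q$ and the Milnor symbol $\{x_1,\ldots,x_n\}$ is torsion on each of its components. More generally, for a class of manifolds that includes all orientable surfaces, we determine exactly which sets of local systems occur as those that extend to augmentations. The Legendrians are built from copies of the Legendrian lift of the Clifford torus, by surgeries that create no new augmentations. For $n=2$, every curve that occurs is realised by a subloose torus, which admits an exact Lagrangian cap.
\end{abstract}

\maketitle

\section{Introduction}

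The Chekanov--Eliashberg algebra $\mathcal A(\Lambda)$ of a closed Legendrian $\Lambda\subset(\R^{2n+1},dz-y\,dx)$ is a differential graded algebra (DGA) over the group ring of $H_1(\Lambda)$; see \cite{Che,EGH,EES07}. One of the most basic invariants that it provides is the set
$$\Aug(\Lambda)\subset\Hom(H_1(\Lambda),\C^*)$$
of rank one local systems that extend to graded augmentations $\mathcal A(\Lambda)\to\C$. Its Zariski closure is the {\bf augmentation variety}, which was introduced by Ng \cite{Ng}. Our goal is to determine which sets and varieties arise in this way.

For a knot, the augmentation variety consists of at most one point, by a result of Leverson \cite{Lev}. Surfaces are much richer. The Legendrian lifts $\Lambda_\Cl$ and $\Lambda_{\OP{Ch}}$ of the Bohr--Sommerfeld covers of the Clifford and Chekanov tori give the curves $1+\lambda(1+\mu)=0$ and $1+\lambda(1+\mu)^2=0$; see \cite{DR11,DRG}. Dimitroglou Rizell--Golovko conjectured in \cite{DRG} that the augmentation variety of such a lift is always given by the superpotential, and this was proved by Blakey--Chanda--Sun--Woodward \cite{BCSW}. It was also pointed out in \cite{DRG} that the realisation problem for augmentation varieties is wide open, both for subloose Legendrians and for Legendrian tori in general.

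The solution is expressed in terms of the Milnor $K$-group $K^M_n(\C)$. A local system $\rho$ on a closed oriented $n$-manifold has a {\bf symbol} $\sigma(\rho)\in K_n^M(\C)$; see Definition \ref{def:symbol}. In terms of the holonomies along a standard basis, it is
$$\sigma(\rho)=\{x_1,\ldots,x_n\}\ \text{ for the $n$-torus},\qquad \sigma(\rho)=\sum_{i=1}^g\{\lambda_i,\mu_i\}\ \text{ for a surface of genus } g.$$

\begin{thm}\label{thm:main}
Let $N$ be a closed connected manifold of dimension $n\ge2$ with $H_1(N)$ torsion-free. Assume that $N$ is equipped with a null-cobordant stable framing, and give it the induced spin structure. A subset $S\subset\Hom(H_1(N),\C^*)$ is equal to $\Aug(\Lambda)$ for some Legendrian embedding $\Lambda\subset\R^{2n+1}$ of $N$ with vanishing Maslov class if and only if
\begin{enumerate}
\item $S$ is constructible and defined over $\Q$; and
\item $\sigma(\rho)=0$ for all $\rho\in S$.
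\end{enumerate}
\end{thm}

The theorem applies to orientable surfaces, to tori, to products of spheres and orientable surfaces, and to all orientable three-manifolds with torsion-free first homology. If all $n$-fold products vanish on $H^1(N;\Q)$, then condition (2) is automatic. For tori we obtain the following.

\begin{cor}\label{cor:tori}
Let $n\ge2$. A closed subvariety $V\subset(\C^*)^n$ is the augmentation variety of a Legendrian $n$-torus in $\R^{2n+1}$, for some spin structure and basis of $H_1$, if and only if $V$ is defined over $\Q$ and $\{x_1,\ldots,x_n\}$ is torsion in $K^M_n(\Q(Z))$ for every $\Q$-irreducible component $Z$ of $V$.
\end{cor}

\begin{example}
Let $n=2$.
\begin{enumerate}
\item The zero locus of the $A$-polynomial of any knot satisfies the condition, by Cooper--Culler--Gillet--Long--Shalen \cite{CCGLS}. It is thus the augmentation variety of a Legendrian torus in $\R^5$.
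\item Every finite subvariety defined over $\Q$ occurs, since $K_2$ of a number field is torsion \cite{Gar}. In contrast, a non-empty augmentation variety of a torus whose Reeb chords all have positive degree is a curve \cite{DRG}.
\item The curve $\lambda+\mu=2$ does not occur, since the tame symbol of $\{\lambda,\mu\}$ at $\lambda=0$ is $2^{\pm1}$, which is not a root of unity.
\end{enumerate}
\end{example}

The main point of Theorem \ref{thm:main} is that the conditions are sufficient. Augmentations are easy to produce by pulling them back along exact Lagrangian cobordisms. The difficulty is to ensure that the positive end has no \emph{other} augmentations. We achieve this for cobordisms of prescribed topology. (See Definition \ref{def:framed} for the notion of a framed Legendrian.)

\begin{thm}\label{thm:cob}
Let $n\geq 2$, let $\Lambda_-\subset\R^{2n+1}$ be a non-empty split union of connected framed Legendrians, and let $W$ be a connected stably framed cobordism from $\Lambda_-$ to a non-empty connected manifold $N$. Then $W$ is realised by an exact Lagrangian cobordism of vanishing Maslov class from $\Lambda_-$ to a Legendrian $\Lambda_+\cong N$ that satisfies
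\begin{equation}\label{eq:cob}
\Aug(\Lambda_+)=\bigl\{\rho|_{\Lambda_+};\ \rho\in\Hom(H_1(W),\C^*),\ \rho|_{\Lambda_-}\in\Aug(\Lambda_-)\bigr\}.
\end{equation}
\end{thm}

We apply this with copies of $\Lambda_\Cl$ at the negative end. Each copy contributes one Steinberg relation $\{z,1-z\}=0$. In this sense, the lift of the Clifford torus generates all augmentation varieties.

Recall that a Legendrian is called \emph{subloose} in \cite{DRG} if it admits an exact Lagrangian cobordism to a loose Legendrian. For curves, this property imposes no further restriction.

\begin{thm}\label{thm:subloose}
Every curve $V\subset(\C^*)^2$ that satisfies the condition of Corollary \ref{cor:tori} is the augmentation variety of a Legendrian torus in $\R^5$ which is subloose but not loose, and which admits an exact Lagrangian cap.
\end{thm}

\begin{rem}
The necessity of condition (2) has several precursors for $n=2$. That augmentation varieties should be Lagrangian goes back to Aganagic--Ekholm--Ng--Vafa \cite{AENV}; for microlocal sheaves, see Shende--Takeda \cite{ST} and Kuo--Li \cite{KL}. The stronger condition in $K_2$ appears in \cite{CCGLS}, in the quantisability criterion of Gukov--Su{\l}kowski \cite{GS}, and in the $K_2$-Lagrangians of Dimofte--Gabella--Goncharov \cite{DGG} and Goncharov--Kontsevich \cite{GK}. See also Treumann--Zaslow \cite{TZ}. Our proof of necessity is a Floer-theoretic relative of Beilinson's microlocal index theorem \cite{Bei} and of the higher torsion of \'Alvarez-Gavela--Igusa--Sullivan \cite{AIS}. We are not aware of an earlier converse.

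The cobordisms in Theorem \ref{thm:cob} are made from Dimitroglou Rizell's ambient surgeries \cite{DR16}. The use of loose surgery discs is inspired by the flexible Lagrangians of Eliashberg--Ganatra--Lazarev \cite{EGL} and the subflexible manifolds of Murphy--Siegel \cite{MS}. The way in which the copies of $\Lambda_\Cl$ are combined is modelled on the gluing equations for ideal tetrahedra \cite{NZ}.
\end{rem}

\section{Background}

Throughout the paper $n\ge2$, and Legendrians are closed, spin, and of vanishing Maslov class unless stated otherwise. We identify $\R^{2n+1}=J^1\R^n$. We write $\Pi\colon J^1\R^n\to T^*\R^n$ for the Lagrangian projection and $\ell(e)$ for the length of a Reeb chord $e$.

\subsection{The Chekanov--Eliashberg algebra}
The algebra $\mathcal A(\Lambda)$ is freely generated by the Reeb chords over $\Z[H_1(\Lambda)]$. Its differential counts pseudoholomorphic discs with boundary on $\Pi(\Lambda)$ and one positive puncture \cite{EES05,EES07}. We take the coefficients to be central, which makes no difference for augmentations with values in $\C$. All augmentations are graded, so they vanish on chords of non-zero degree. We use the following standard facts.
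\begin{itemize}
\item The set $\Aug(\Lambda)$ is invariant under Legendrian isotopy, and it is empty when $\Lambda$ is loose \cite{Mur}. Changing the spin structure by a class in $H^1(\Lambda;\{\pm1\})$ multiplies $\Aug(\Lambda)$ by that class.
\item The augmentations form an affine variety over $\Q$. By Chevalley's theorem, $\Aug(\Lambda)$ is therefore constructible and defined over $\Q$.
\item An exact spin Lagrangian cobordism $W$ from $\Lambda_-$ to $\Lambda_+$ of vanishing Maslov class induces a DGA morphism $\Phi\colon\mathcal A(\Lambda_+)\to\mathcal A(\Lambda_-)$, where both sides are given coefficients in $\C[H_1(W)]$; see \cite{Ekh08,Kar}. Hence the inclusion ``$\supset$'' in \eqref{eq:cob} always holds.
\end{itemize}
A {\bf split union} is a union of Legendrians that lie over disjoint balls in $\R^n$. It has no mixed chords, so its set $\Aug$ is the product of those of the components.

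\subsection{Framed Legendrians and the lift of the Clifford torus}
The Lagrangian projection gives a canonical trivialisation of $T\Lambda\otimes\C$.

\begin{defn}\label{def:framed}
A Legendrian is \emph{framed} if it is equipped with a stable framing of $T\Lambda$ whose complexification is homotopic to the canonical trivialisation.
\end{defn}

Framed Legendrians and cobordisms carry the induced spin structures. When $n=2$ there is no further information in a framing. Indeed, since $\pi_2(SO)=0$, stable framings of surfaces are the same as spin structures, and they extend over every spin cobordism. Since $\pi_1(SU)=\pi_2(SU)=0$, the condition on the complexification is just the vanishing of the Maslov class.

Let $\Lambda^n_\Cl\cong\Lambda_\Cl\times T^{n-2}$ be the Legendrian torus in $\R^{2n+1}$ obtained by spinning the front of $\Lambda_\Cl$ repeatedly.

\begin{lem}\label{lem:clifford}
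There is an identification $\Lambda^n_\Cl\cong (S^1)^n$ and a product framing that makes $\Lambda_\Cl^n$ a framed Legendrian with
$$\Aug(\Lambda_\Cl^n)=\{x\in(\C^*)^n;\ x_1+x_2=1\}.$$
The framing is bounding on both circles if $n=2$, and on the last $n-2$ circles if $n>2$.
\end{lem}

\begin{proof}
By \cite{DR11} and \cite[Section 6.2]{DRG}, the torus $\Lambda_\Cl$ has one chord of degree one and one of degree two. For the Lie group spin structure, the differential of the former is $1+\lambda(1+\mu)$. Here $\mu$ is the circle over the cone point of the front. Take $x_1=\mu$ and $x_2=\lambda^{-1}$ as a basis, and change the spin structure along both circles. This gives the case $n=2$.

Spinning produces a framed Legendrian, with the bounding framing on the new circle. After a perturbation by a perfect Morse function on $T^{n-2}$, there is a single chord of degree one, and all other chords have higher degree. The flow trees \cite{Ekh07} that start at this chord stay in the slice over the minimum, so they are the three trees of $\Lambda_\Cl$. This gives the equation $\pm x_1\pm x_2=1$, and we adjust the signs by the choice of spin structure on $\Lambda_\Cl$.
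\end{proof}

\subsection{Milnor $K$-theory}
For a field $F$, the ring $K^M_*(F)$ is the tensor algebra of $F^*$ modulo the Steinberg relations $z\otimes(1-z)$. The class of $x_1\otimes\cdots\otimes x_n$ is written $\{x_1,\ldots,x_n\}$, and it is skew-symmetric. We need the following results.
\begin{itemize}
\item[(K1)] For $n\ge2$, the group $K_n^M(\C)$ is a $\Q$-vector space and $K_n^M(\Q)$ is torsion. The kernel of $K^M_n(F)\to K^M_n(F')$ is torsion for every field extension $F\subset F'$. See \cite{BT}.
\item[(K2)] Quillen's $K$-groups have a decomposition $K_j(F)\otimes\Q=\bigoplus_{i\le j}K_j(F)^{(i)}$ by weights, which is natural and compatible with products. The product of units induces an isomorphism $K_j^M(F)\otimes\Q\cong K_j(F)^{(j)}$. See \cite{Sou}.
\end{itemize}

\begin{defn}\label{def:symbol}
Let $N$ be a closed oriented $n$-manifold and let $\rho\colon H_1(N)\to\C^*$. Regard $\C^*$ as a discrete group. The \emph{symbol} $\sigma(\rho)$ is the image of $[N]$ under
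$$H_n(N;\Q)\xrightarrow{\rho_*}H_n(B\C^*;\Q)=\ext^n(\C^*\otimes\Q)\longrightarrow K^M_n(\C).$$
\end{defn}

\section{Surgeries that create no new augmentations}\label{sec:surgery}

In this section we prove Theorem \ref{thm:cob}, one handle at a time.

\subsection{Realising a handle}\label{sec:handle}
We recall the ambient surgery from \cite{DR16}. For a function $\varphi$ on $\R^n$ with zero as a regular value, let $\Lambda(\varphi)$ be the Legendrian with front $z=\pm\varphi^{3/2}$ over $\{\varphi\ge0\}$. For $1\le j\le n$, write $x=(x',x'')\in\R^j\times\R^{n-j}$. The model before the surgery consists of $\Lambda(\varphi_-)$ and the isotropic disc $D$, where
$$\varphi_-=|x'|^2-|x''|^2-1,\qquad D=\{|x'|\le1,\ x''=y=z=0\}.$$
In the \emph{critical} case $j=n$, we allow $\varphi_-$ to be any function of $r=|x|$ that has a zero and has positive derivative for $r>0$. Then $D$ is the disc bounded by the cusp edge.

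The surgery replaces $\varphi_-$ by a function $\varphi_+\ge\varphi_-$ which is small and positive along $D$, and it changes the Legendrian only in a thin neighbourhood of $D$. The only critical point of $\varphi_+$ in $\{\varphi_+\geq 0\}$ is the origin, which gives a Reeb chord $c$ of degree $|c|=n-j$. Identify the symplectisation with $T^*(\R_{>0}\times\R^n)$. The associated cobordism is generated by the functions $\pm t\varphi_t^{3/2}$, where $\varphi_t$ increases from $\varphi_-$ to $\varphi_+$ for $1\le t\le1+\delta$. It has one handle, of index $j$. For any given $\delta>0$, a sufficiently thin handle lies over any prescribed neighbourhood of $D$.

A {\bf surgery chart} for $\Lambda_-$ is a strict contact embedding of $O\times\R$, with $O\subset T^*\R^n$ a neighbourhood of $D$, under which the preimage of $\Lambda_-$ is exactly $\Lambda(\varphi_-)$. A surgery in such a chart adds the single chord $c$.

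\begin{lem}\label{lem:handle}
Let $\Lambda_-$ be framed, and let $W$ be a stably framed cobordism from $\Lambda_-$ with one handle, of index $1\le j\le n$. After a Legendrian isotopy of $\Lambda_-$, the cobordism $W$ is realised by a surgery in a surgery chart. If $j<n$, the isotopy is arbitrarily small, and $\Lambda_+$ is framed by the framing of $W$.
\end{lem}

\begin{proof}
The attaching map identifies a neighbourhood of $\partial D$ in $\Lambda(\varphi_-)$ with an open subset of $\Lambda_-$. This identification extends to a strict contact embedding near $\partial D$. Along the core of the handle, we compare the complexified framing of $W$ with the canonical trivialisation of the model cobordism. This extends the derivative $\partial D\to U(n)$ of the embedding over $D$; note that $\pi_k(U(n))$ is stable for $k\le n$.

By Gromov's h-principle for isotropic immersions \cite[Chapter 7]{CE}, the extension is realised, up to homotopy relative to the boundary, by an isotropic immersion of $D$ with a trivialised symplectic normal bundle. Generically $D$ is embedded and its interior misses $\Lambda_-$. The neighbourhood theorem then embeds a neighbourhood of $D$ in the model. By construction, the canonical trivialisation of the resulting cobordism is homotopic to the complexified framing.

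If $j<n$, then generically no Reeb chord of $\Lambda_-\cup D$ has an end on $D$, and we have a surgery chart. If $j=n$, then generically no such chord has an end at the centre of $D$. We deform $\varphi_-$ so that the cusp edge moves in to a very small radius, while the Legendrian changes only in a thin neighbourhood of $D$. The remaining small disc has a surgery chart.
\end{proof}

\subsection{The induced DGA morphism}
Let $W$ be the cobordism of a sufficiently thin surgery in a surgery chart. If $j=n$, assume that $\Lambda_+$ is connected, so that $H_1(W)=H_1(\Lambda_+)\oplus\Z\tau$ for a loop $\tau$ which crosses the cocore once. With $\Z_2$-coefficients, \cite[Theorem 1.1]{DR16} states that $\Phi$ is surjective, with kernel generated by $c$ if $j<n$ and by $c-1$ if $j=n$. We need the version with coefficients in $\C[H_1(W)]$.

\begin{lem}\label{lem:phi}
The morphism $\Phi$ is surjective. Its kernel is generated by $c$ if $j<n$. If $j=n$, it is generated by $c-m\tau$, for an odd integer $m$ and a suitable choice of $\tau$.
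\end{lem}

\begin{proof}
Take an almost complex structure for which the projection to $T^*\R^n$ is holomorphic. By compactness, the conclusions below persist under a small generic perturbation. By Stokes' theorem, a disc with boundary on $W$, positive puncture $e$, and negative punctures $e_1,\ldots,e_k$ has a projection of area at most
$$(1+\delta)\ell(e)-\sum\ell(e_i).$$

Let $e\ne c$. By monotonicity near the double point $\Pi(e)$, a non-constant projection has area bounded below by a positive constant that is independent of $\delta$ and of the handle. For small $\delta$, all $e_i$ are then strictly shorter than $e$. The only disc with constant projection is the trivial strip, which is regular. Thus $\Phi(e)$ is a unit times $e$, plus a polynomial in shorter chords. It follows that $\Phi$ is surjective, with kernel generated by $c-\Phi(c)$, provided that $\Phi(c)\in\C[H_1(W)]$.

The chord $c$ is arbitrarily short, so discs with positive puncture $c$ have no negative punctures. If $j<n$, then $\Phi(c)=0$ for degree reasons. If $j=n$, then monotonicity confines the projections of these discs to $O$. Their boundaries therefore run inside the contractible handle from one sheet to the other, and they all define the same class $\tau$. Hence $\Phi(c)=m\tau$, and $m$ is odd by the result cited above.
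\end{proof}

\begin{cor}\label{cor:elementary}
Equality \eqref{eq:cob} holds for $W$ if $j<n$. It also holds if $j=n$ and $\varepsilon(c)\ne0$ for every augmentation $\varepsilon$ of $\Lambda_+$.
\end{cor}

\begin{proof}
Let $\varepsilon$ be an augmentation of $\Lambda_+$. It suffices to extend its local system over $W$ in such a way that $\varepsilon$ vanishes on $\ker\Phi$, since $\varepsilon$ then descends to $\mathcal A(\Lambda_-)$. If $j=n$, we put $\varepsilon(\tau)=\varepsilon(c)/m$. If $j<n$, then $\varepsilon(c)=0$ for degree reasons, and we only have to extend the local system.

For $j<n-1$ we have $H_1(W)=H_1(\Lambda_+)$. For $j=n-1$ we have $H_1(W)=H_1(\Lambda_+)/\beta$, where $\beta$ is the belt circle. The discs that contribute to $\partial c$ are confined to the chart, where they correspond to the two flow lines from $c$ to the cusp edge along the $x''$-axis \cite{Ekh07}. Thus $\partial c$ is a unit times $1\pm\beta$. The sign is negative because $\Phi(\partial c)=0$. Hence $\varepsilon(\beta)=1$.
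\end{proof}

\subsection{Critical surgery along a loose disc}\label{sec:critical}
We now arrange that $\varepsilon(c)\neq 0$. The tool is the observation that a Legendrian may pass through itself at a chord on which an augmentation vanishes.

\begin{lem}\label{lem:crossing}
Let $\Lambda_s$ be a smooth family of Legendrian immersions whose Lagrangian projections have transverse double points and are independent of $s$ near these. Assume that $\Lambda_s$ is embedded for $s\ne0$, and that $\Lambda_0$ has one self-intersection. Let $c_s$ be the corresponding short chord of $\Lambda_s$. For a generic almost complex structure and small $s$, every augmentation of $\Lambda_s$ which vanishes on $c_s$ gives an augmentation of $\Lambda_{-s}$.
\end{lem}

\begin{proof}
Monotonicity gives $\partial c_{\pm s}=0$ for small $s$. Consider the rigid discs on $\Pi(\Lambda_0)$ with one positive puncture and no corner at $c_0$. A limit of such discs, on $\Pi(\Lambda_0)$ or on $\Pi(\Lambda_s)$ as $s\to0$, cannot have a node at $c_0$. Indeed, the part of the limit that such a node separates from the positive puncture would be non-constant, and its area would be at most $\ell(c_0)=0$. These moduli spaces are thus compact and regular, and they persist, with their signs and homology classes, for all small $s$. Hence $\mathcal A(\Lambda_s)/\langle c_s\rangle\cong\mathcal A(\Lambda_{-s})/\langle c_{-s}\rangle$.
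\end{proof}

\begin{prop}\label{prop:critical}
After a Legendrian isotopy of $\Lambda_-$ supported in a given critical surgery chart, the surgery can be performed in a smaller chart so that $\varepsilon(c)\ne0$ for every augmentation $\varepsilon$ of $\Lambda_+$.
\end{prop}

\begin{proof}
We work in the given chart. The constructions are rotationally symmetric, so they are described by profile curves in $J^1\R_{\geq0}$.

\emph{The construction.} Insert a very small zigzag in the profile of $D$, at a positive radius, and call the resulting Legendrian disc $D^\flat$. It is flat away from the zigzag. The Lagrangian projection of its profile has one small loop, which gives one chord. This chord is a local minimum of the height difference between two strands whose Maslov potentials differ by two, so it has degree one. The product of a zigzag with $S^{n-1}$ contains a loose chart \cite{Mur}. Hence $D^\flat$ is loose in the complement of $\Lambda_-$.

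Now push the cusp edge inwards along $D^\flat$, inside a very thin standard neighbourhood of $D^\flat$, until it has passed the zigzag. The remaining flat central disc has a surgery chart. Perform the surgery there, with $\varphi_+^{3/2}=h+s\kappa$. Here $h(r)$ is increasing with a non-degenerate minimum $h(0)=0$, the bump function $\kappa$ equals one near the origin, and $s>0$. We take $s$ so small that Lemma \ref{lem:crossing} applies to this family.

Inside the original chart, $\Lambda_+$ consists of two nearby copies $D^+$ and $D^-$ of an extension of $D^\flat$. The Maslov potential of the upper copy $D^+$ exceeds that of $D^-$ by one. Apart from $c$, there are four $S^{n-1}$-families of chords in the chart, all close to the chords of $D^\flat$. Exactly one of these families starts on $D^-$ and ends on $D^+$. After a small Morse perturbation, it gives two chords of different lengths, and their degrees are $2$ and $n+1$.

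\emph{The chord $c$ is augmented.} Suppose that $\varepsilon(c)=0$. By Lemma \ref{lem:crossing}, we still have an augmentation after replacing $s$ by $-s$. Choose a non-increasing function $\psi(r)$ which equals one from the centre to beyond the zigzag, and which drops to zero over the flat outer part of $D^\flat$. Lower the front of $D^+$ by $T\psi$, for $T\ge0$. Where $\psi'\ne0$, the height difference of the two sheets remains strictly increasing in $r$. Elsewhere the Lagrangian projection is unchanged. So no double points of the Lagrangian projection appear or disappear.

The only chords that become shorter are the two of degrees $2$ and $n+1$, and every augmentation vanishes on them. Lemma \ref{lem:crossing} and Legendrian isotopy invariance thus show that augmentations exist for every $T$ for which the Legendrian is embedded. Continue until $T$ is several times the height of the zigzag. Since the zigzag is very small, the deformation stays in the chart. At this point $D^+$ misses the spun of a box containing the zigzag of $D^-$. The Legendrian is therefore loose and has no augmentation, which is a contradiction.
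\end{proof}

Note that $\Lambda_+$ is, up to Legendrian isotopy, the result of a surgery along the loose disc $D^\flat$.

\subsection{Proof of Theorem \ref{thm:cob}}
Choose a handle decomposition of $W$ which is ordered by index and has no handles of index $0$ or $n+1$. Realise the handles of index less than $n$ successively by Lemma \ref{lem:handle}. This creates no mixed chords, and the result is framed.

The handles of index $n$ are attached along disjoint spheres in this framed Legendrian. The proof of Lemma \ref{lem:handle} gives surgery discs for all of them, and these are generically disjoint. We perform the surgeries one after another, each time shrinking the disc and applying Proposition \ref{prop:critical}. These handles are dual to one-handles attached to $N$, so all of the levels involved are connected. The Maslov class of the cobordism remains zero, since handles of index at least two add no generators to $H_1$.

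By Corollary \ref{cor:elementary}, Equality \eqref{eq:cob} holds for each handle. It also holds for the concordances induced by the Legendrian isotopies. Finally, it is preserved under concatenation, since two local systems that are isomorphic along the common end can be glued. \qed

\section{Realisation of augmentation varieties}\label{sec:realisation}

Here we show that the conditions in Theorem \ref{thm:main} are sufficient. Write $H=H_1(N)\cong\Z^d$, and let $\omega\in\ext^nH$ be the image of $[N]$ in $H_n(BH)$. Then $\sigma(\rho)$ is the image of $\rho_*\omega$ in $K_n^M(\C)$. Fix a set $S\subset(\C^*)^d$ that satisfies (1) and (2). We may assume that $S\ne\emptyset$, since the empty set is realised by a loose embedding.

\subsection{A torus whose augmentation variety is a point}
In a three-dimensional cobordism we cannot freely kill classes in $H_1$ by surgery. The following torus is a substitute.

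\begin{lem}\label{lem:point}
There is a Legendrian torus $\Lambda_{\OP{pt}}\subset\R^5$ with a null-cobordant spin structure for which $\Aug(\Lambda_{\OP{pt}})$ consists of the trivial local system only.
\end{lem}

\begin{proof}
Take four copies of $\Lambda_\Cl$, with bases $a_i,b_i$ as in Lemma \ref{lem:clifford}. The equation in that lemma is symmetric, so we may name the generators such that $a_i\cdot b_i=1$ for $i=1,2$ and $a_i\cdot b_i=-1$ for $i=3,4$. Join the copies by three one-handles. The classes
$$a_3-a_4,\qquad a_1+a_2-a_3-a_4,\qquad b_1+b_2-b_3-b_4$$
form a basis of a primitive isotropic sublattice, so they are represented by disjoint simple curves with connected complement. The quadratic form of the spin structure vanishes on them. Attaching two-handles along these curves thus gives a spin cobordism to a torus, whose homology has the basis $\lambda=a_1-a_3$, $\mu=b_1-b_2$.

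We apply Theorem \ref{thm:cob}. The local systems in \eqref{eq:cob} are given by $\rho(a_i)=z_i$ and $\rho(b_i)=1-z_i$, where
$$z_3=z_4,\qquad z_1z_2=z_3^2,\qquad(1-z_1)(1-z_2)=(1-z_3)^2.$$
These equations give $z_1+z_2=2z_3$, and so they are equivalent to $z_1=z_2=z_3=z_4$. Solutions exist, and all of them satisfy $\rho(\lambda)=\rho(\mu)=1$.
\end{proof}

\subsection{Steinberg relations in families}
We first bring the equations of $S$ into a normal form, as in proofs of Mn\"ev's universality theorem \cite{Mnev}.

\begin{lem}\label{lem:normal}
The set $S$ is the projection to the first $d$ coordinates of a subset $E\subset(\C^*)^M$ that is defined by equations between monomials and equations of the form $x_i+x_k=1$.
\end{lem}

\begin{proof}
By (1), the set $S$ is the projection of the zero set in $(\C^*)^d\times\C^m$ of finitely many integer polynomials. Write each of the last $m$ variables as a difference of two variables in $\C^*$. Every equation then has the form $m_1+\cdots+m_k=m_1'+\cdots+m'_l$, with monomials of coefficient one. Replace it by
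$$p_0=p_0',\qquad p_i=p_{i-1}+m_i,\qquad p_i'=p_{i-1}'+m_i',\qquad p_k=p_l',$$
with new variables in $\C^*$. No solutions are lost, since a generic choice of $p_0$ makes all of the partial sums non-zero. Finally, rewrite $p_i=p_{i-1}+m_i$ as $u+v=1$, with new variables $u=p_{i-1}/p_i$ and $v=m_i/p_i$, and do the same for the primed equations.
\end{proof}

Next we show that the pointwise condition (2) can be expressed by one identity. Let $R$ be a finitely generated commutative $\Q$-algebra, and let $\varrho\colon H\to R^*$ be a homomorphism. The \emph{image} of $(R,\varrho)$ is the set of compositions of $\varrho$ with algebra maps $R\to\C$. When $z$ and $1-z$ are units, write $\Delta(z)=z\wedge(1-z)$, and note that $-\Delta(z)=\Delta(1-z)$.

\begin{lem}\label{lem:steinberg}
There is a pair $(R,\varrho)$ whose image contains $S$ and which satisfies an identity
\begin{equation}\label{eq:steinberg}
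\varrho_*\omega=\sum_k\Delta(z_k)\wedge u_{k,3}\wedge\cdots\wedge u_{k,n}\quad\text{in }\ext^n(R^*\otimes\Q),
\end{equation}
where $z_k$, $1-z_k$ and $u_{k,i}$ belong to $R^*$.
\end{lem}

\begin{proof}
Let $Z$ be a $\Q$-irreducible component of the closure of $S$. Then $S$ contains a point $\rho$ which is generic in $Z$ over $\Q$. Since $\sigma(\rho)=0$, an identity \eqref{eq:steinberg} holds over $\C$, and hence over a finitely generated subalgebra $R\subset\C$. The image of this pair is constructible and dense in $Z$. By Noetherian induction, $S$ is covered by the images of finitely many pairs that satisfy \eqref{eq:steinberg}.

It remains to merge two such pairs. Put $R=R_1\times R_2$ and $\varrho=(\varrho_1,\varrho_2)$. For $u\in R_1^*$ and $v\in R_2^*$ write $[u,v]=(u,1)\wedge(1,v)$, and call a wedge of units \emph{mixed} if it has such a factor. Since $\Delta(\frac12)=0$, the element $\Delta(z,\frac12)$ agrees with $(z,1)\wedge(1-z,1)$ up to mixed terms, and similarly for the second factor. Hence \eqref{eq:steinberg} holds over $R$ up to finitely many mixed wedges. It suffices to express a given $[u,v]$ as a sum of elements $\Delta(z)$, after enlarging $R_1$ and $R_2$ in such a way that all algebra maps to $\C$ extend.

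Adjoin a variable $t$ to $R_1$, and invert $t$, $1-t$ and $1-tu$. Adjoin $s_1,s_2$ to $R_2$, invert $s_i$ and $1\pm s_i$, and impose the relation
$$v=\frac{1+s_1}{1-s_1}\cdot\frac{1+s_2}{1-s_2}.$$
All algebra maps to $\C$ extend, since each of the two fractions takes every value except $0$ and $\pm1$. For $s=s_i$, expanding gives
$$\Delta(tu,-s)-\Delta(tu,s)-\Delta(t,-s)+\Delta(t,s)=\Bigl[u,\frac{1+s}{1-s}\Bigr]-\Bigl[\frac{1-tu}{1-t},-1\Bigr].$$
The last term vanishes rationally. The sum of the identities for $s_1$ and $s_2$ is the required expression for $[u,v]$.
\end{proof}

\subsection{Proof of sufficiency in Theorem \ref{thm:main}}
Take $(R,\varrho)$ from Lemma \ref{lem:steinberg}, and replace $R$ by its tensor product over $\Q[H]$ with the coordinate ring of $E$. Then \eqref{eq:steinberg} still holds, and the image is exactly $S$. Moreover, $R$ contains units $x_1,\ldots,x_M$ that satisfy the equations of $E$. Embed $R^*$ in a divisible abelian group $G$.

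\emph{A computation in framed bordism.} For $g\in G$, let $[g]\in\Omega_1^{\OP{fr}}(BG)$ be the class of the corresponding loop with its bounding framing. This is additive in $g$. The Pontryagin product is graded commutative, and $G^{\otimes n}$ is a $\Q$-vector space because $G$ is divisible and $n\ge2$. We thus obtain a natural homomorphism
$$\theta\colon\ext^n(G\otimes\Q)\to\Omega_n^{\OP{fr}}(BG),\qquad g_1\wedge\cdots\wedge g_n\mapsto[g_1]\cdots[g_n].$$
For the group $H\otimes\Q$ in place of $G$, the reduced homology of the classifying space is rational, so $\theta$ is an isomorphism onto the reduced bordism group. Since $N$ is null-cobordant, the class of $N\to B(H\otimes\Q)$ is $\theta(\omega)$. Extending $\varrho$ to a homomorphism $H\otimes\Q\to G$, we conclude that
\begin{equation}\label{eq:bordism}
[N,\varrho]=\theta(\varrho_*\omega)\in\Omega_n^{\OP{fr}}(BG).
\end{equation}
Similarly, a copy of $\Lambda_\Cl^n$ whose circles are \emph{labelled} by $g_1,\ldots,g_n\in G$ represents $\theta(g_1\wedge\cdots\wedge g_n)$. For $n>2$, the framings of the first two circles do not matter here. A change of framing adds $\eta\in\Omega_1^{\OP{fr}}=\Z_2$ to the class of a circle, and $\eta\cdot[g_3]=0$ by divisibility.

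\emph{The cobordism.} Let $\Lambda_-$ be the split union of the following labelled copies of $\Lambda_\Cl^n$:
\begin{itemize}
\item one copy labelled $(z_k,1-z_k,u_{k,3},\ldots,u_{k,n})$ for each term in \eqref{eq:steinberg};
\item two copies, labelled $(x_i,x_k,1,\ldots,1)$ and $(x_k,x_i,1,\ldots,1)$, for each equation $x_i+x_k=1$ of $E$; and
\item one copy labelled $(\frac12,\frac12,1,\ldots,1)$, which ensures that $\Lambda_-\neq\emptyset$.
\end{itemize}
The copies of the last two kinds contribute zero to the bordism class. By \eqref{eq:steinberg} and \eqref{eq:bordism}, there is a framed cobordism $W$ over $BG$ from $\Lambda_-$ to $N$. After interior $0$-surgeries, $W$ is connected and the image $A$ of $H_1(W)\to G$ contains $x_1,\ldots,x_M$. Represent generators of the kernel of $H_1(W)\to A$ by disjoint embedded circles.

If $n\ge3$, we perform framed surgeries on these circles, after which $H_1(W)=A$. If $n=2$, we instead remove tubular neighbourhoods of the circles. The new boundary tori have null-cobordant spin structures, and any two such spin tori are diffeomorphic. We can therefore identify them with copies of $\Lambda_{\OP{pt}}$, which we add to $\Lambda_-$. A local system on the new cobordism that is trivial on these tori is the same as a character of $A$.

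\emph{Conclusion.} In both cases, Theorem \ref{thm:cob} gives a Legendrian embedding $\Lambda$ of $N$ for which $\Aug(\Lambda)$ is the set of compositions $\chi\circ\varrho$, where $\chi\colon A\to\C^*$ satisfies $\chi(g_1)+\chi(g_2)=1$ for each of the labels $(g_1,\ldots,g_n)$ above. For any such $\chi$, the point $(\chi(x_1),\ldots,\chi(x_M))$ lies in $E$, and so $\chi\circ\varrho\in S$. Conversely, every point of $S$ comes from an algebra map $R\to\C$. The induced character of $R^*$ satisfies all of these equations, and it extends to $G$ since $\C^*$ is divisible. Thus $\Aug(\Lambda)=S$. \qed

\section{The vanishing of the symbol}\label{sec:symbol}

The necessity of condition (2) holds without any assumption on framings or on $H_1$.

\begin{thm}\label{thm:symbol}
Let $\Lambda\subset\R^{2n+1}$ be a closed connected spin Legendrian of vanishing Maslov class. Then $\sigma(\rho)=0$ for every $\rho\in\Aug(\Lambda)$.
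\end{thm}

The idea is as follows. An augmentation gives a family of acyclic Floer complexes parametrised by $\R^n\cup\{\infty\}$, and the class of this family in $K_n(\C)$ is zero. Locally the family is filtered by action, with graded pieces that are defined over $\Z$ up to a twist by $\rho$. This allows us to compute the same class in terms of the symbol.

\subsection{The Floer complexes of the cotangent fibres}
Fix an augmentation $\varepsilon$ that extends $\rho$, and let $L$ be the local system of lines with holonomy $\rho$. Using the capping paths, we regard $\varepsilon(e)$ as a map between the fibres of $L$ at the ends of the chord $e$. We take $\Lambda$ to be generic, so that the base projection $\pi\colon\Lambda\to\R^n$ has finite fibres.

For $q\in\R^n$, consider the Lagrangian plane
$$F_q=\{x=\nabla_y(\kappa(y)\langle q,y\rangle)\}\subset T^*\R^n,$$
where $\kappa$ has compact support and equals one on a large ball. It agrees with the cotangent fibre over $q$ near $\Pi(\Lambda)$, and it is independent of $q$ at infinity. For generic $q$, put
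$$C(q)=\bigoplus_{\pi(p)=q}L_p,$$
graded by a Maslov potential. We orient $\Lambda$ so that the local degree of $\pi$ at $p$ is $(-1)^{|p|}$.

We use the standard Floer theory of an exact immersion with an augmentation \cite{AJ,CDGG,EES07}, with moving boundary conditions \cite[Section 8k]{Sei}. Given a path $q(s)$, we count pseudoholomorphic strips $u\colon\R\times[0,1]\to T^*\R^n$ such that $u(s,0)\in F_{q(s)}$, and such that $u(\cdot,1)$ lifts to $\Lambda$ away from finitely many negative punctures $e_i$. A strip is weighted by its sign and by the parallel transport in $L$, with $\varepsilon(e_i)$ inserted at the punctures. The almost complex structures are domain dependent and lie in a fixed $C^\infty$-bounded set. Near $\R\times\{1\}$ they agree with the one that defines $\mathcal A(\Lambda)$. Breakings at Reeb chords then cancel, since $\varepsilon\circ\partial=0$.

Constant paths define the differential of $C(q)$. For an affine simplex with generic vertices $q_0,\ldots,q_k$, we use the image of a fixed $(k-1)$-dimensional cube of broken paths from the first to the last vertex of the standard simplex. Choosing the data by induction on $k$ gives the usual higher continuation maps $\phi_{0\cdots k}\colon C(q_0)\to C(q_k)$, which satisfy
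\begin{equation}\label{eq:nerve}
d\phi_{0\cdots k}\pm\phi_{0\cdots k}d=\sum_{0<i<k}\pm\bigl(\phi_{0\cdots\hat\imath\cdots k}-\phi_{i\cdots k}\phi_{0\cdots i}\bigr).
\end{equation}
In other words, they form a simplex in the dg nerve of chain complexes. Each $\phi_{01}$ is a homotopy equivalence, with inverse and homotopies defined by paths in the same edge. In all of these counts, Stokes' theorem shows that a strip from $p$ to $p'$ satisfies
\begin{equation}\label{eq:energy}
0\le\OP{area}(u)\le z(p)-z(p')-\sum\ell(e_i)+\OP{const}\cdot\OP{length}(q(\cdot)).
\end{equation}

Fix a metric on $\Lambda$. For nearby points $p,p'\in\Lambda$, the parallel transport $L_p\to L_{p'}$ along the shortest geodesic will be called the {\bf short transport}.

\begin{lem}\label{lem:local}
Let $q_*\in\R^n$, and order $\pi^{-1}(q_*)=\{p_1,\ldots,p_m\}$ so that $z(p_1)\le\cdots\le z(p_m)$. Choose small convex balls $B_a\subset\Lambda$ about the points $p_a$, with disjoint closures. There is a ball $U$ about $q_*$ such that $\pi^{-1}(U)\subset\bigcup B_a$, and such that the following holds for the above maps whenever they are defined by simplices of dimension at most $n$ in $U$. The matrix coefficient from a point of $B_a$ to a point of $B_b$ vanishes if $b>a$, and it is an integer multiple of the short transport if $b=a$.
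\end{lem}

\begin{proof}
Consider a sequence of strips from $B_a$ to $B_b$, with $b\ge a$, for balls $U$ that shrink to $q_*$. The paths converge uniformly with all derivatives to the constant path, and their lengths tend to zero. By \eqref{eq:energy}, the strips eventually have no punctures, and their areas tend to zero. The mean value inequality then shows that $|du|\to0$ uniformly. Hence $u(\cdot,1)$ is uniformly close to $F_{q_*}$, so its continuous lift to $\Lambda$ is uniformly close to the finite set $\pi^{-1}(q_*)$. By connectedness, this lift stays in a single ball. Thus $b=a$, and the weight of the strip is plus or minus the short transport.
\end{proof}

\subsection{A diagram of triangular categories}
Triangulate a large cube in $\R^n$ so finely that the star of each vertex $i$ lies in a ball $U_i$ as in Lemma \ref{lem:local}, and so that the stars of the boundary vertices miss $\pi(\Lambda)$. We may assume that all barycentres are generic. Cone off the boundary to obtain a triangulated sphere $X\cong S^n$. The ordering of the balls $B_a$ defines a total preorder $\ge_i$ on the part of $\Lambda$ over the star of $i$. We write $p\sim_ip'$ if $p$ and $p'$ lie in the same ball.

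For a simplex $I$ of $X$, define an additive category $\mathcal B_I$. Its objects are finite sums of points of $\Lambda$ over the open star of $I$, and
$$\Hom(p,p')=\begin{cases}
\Hom_\C(L_p,L_{p'}),&p>_ip'\text{ for all }i\in I,\\
\Z\cdot(\text{short transport}),&p\ge_ip'\text{ for all }i\in I,\text{ and }p\sim_ip'\text{ for some }i\in I,\\
0,&\text{otherwise.}
\end{cases}$$
These groups are closed under composition. Indeed, if $p\ge_ip'\ge_ip''$ and $p\sim_ip''$, then all three points lie in one convex ball. For $I\subset J$ there is an inclusion $\mathcal B_J\subset\mathcal B_I$. These inclusions commute with the faithful functors $p\mapsto L_p$ to vector spaces.

Let $\mathcal G_I\subset\mathcal B_I$ be the groupoid of short transports between points that satisfy $p\sim_ip'$ for \emph{all} $i\in I$. It is equivalent to a finite set $P_I$, and $\mathcal G_J\subset\mathcal G_I$ when $I\subset J$. The space
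$$Y=\OP{hocolim}_IB\mathcal G_I$$
is therefore homotopy equivalent to the simplicial complex with one simplex for each pair $(I,\xi)$, $\xi\in P_I$. Define $f\colon\Lambda\to Y$ by sending a point $p$ over the interior of $I$ to the point over $\pi(p)$ in the simplex $(I,[p])$. The functors $p\mapsto L_p$ define a local system $L_Y$ on $Y$, and $f^*L_Y\cong L$.

We write $K(\mathcal B_I)$ for the connective $K$-theory spectrum of the stable $\infty$-category of bounded complexes in $\mathcal B_I$; see e.g.~\cite{BGT}.

\begin{lem}\label{lem:assembly}
There is an equivalence $\OP{hocolim}_IK(\mathcal B_I)\simeq Y_+\wedge K(\Z)$, under which the map to $K(\C)$ becomes the composition
\begin{equation}\label{eq:assembly}
Y_+\wedge K(\Z)\xrightarrow{L_Y}B\C^*_+\wedge K(\Z)\xrightarrow{\otimes}K(\C).
\end{equation}
\end{lem}

\begin{proof}
The set $P_I$ is partially ordered by the relations $\ge_i$, and morphisms between different classes only go downwards. Points in the same class are isomorphic and have endomorphism ring $\Z$. The category of complexes thus has a semiorthogonal decomposition into copies of $\OP{Perf}(\Z)$ indexed by $P_I$. By the additivity theorem, the map $(B\mathcal G_I)_+\wedge K(\Z)\to K(\mathcal B_I)$ induced by $(p,M)\mapsto p\otimes M$ is an equivalence. It is natural in $I$, and its composition with the map to $K(\C)$ is induced by $(p,M)\mapsto L_p\otimes M$. Now take homotopy colimits.
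\end{proof}

\subsection{Proof of Theorem \ref{thm:symbol}}
Choose Floer data on the barycentric subdivision of $X$, with zero complexes over the cone. Let $X_I$ be the dual cell of $I$, that is, the subcomplex spanned by the barycentres of the simplices that contain $I$. It is contractible, and $\OP{hocolim}_IX_I\simeq X$.

Over $X_I$, Lemma \ref{lem:local} applies for every $i\in I$. The differentials, the continuation maps, and the homotopy inverses with their homotopies are therefore morphisms of $\mathcal B_I$. By faithfulness they satisfy \eqref{eq:nerve} there. We obtain maps from $X_I$ to the space of objects of the $\infty$-category of complexes in $\mathcal B_I$, and these maps are strictly compatible with inclusions. Passing to $K$-theory and to homotopy colimits, Lemma \ref{lem:assembly} gives a map
$$\Sigma^\infty X_+\to Y_+\wedge K(\Z).$$
Write the image of the rational fundamental class of $X$ as
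$$\sum_j\zeta_j,\qquad\zeta_j\in H_{n-j}(Y;\Q)\otimes K_j(\Z).$$

First, $\sum\zeta_j$ is sent to zero in $K_n(\C)\otimes\Q$. Indeed, $X$ is connected and some $C(q)$ vanishes, so all of the complexes $C(q)$ are acyclic over $\C$. The space of acyclic complexes is contractible.

Second, $\zeta_0=f_*[\Lambda]$. To see this, apply the rank map $K(\Z)\to H\Z$. Since the cells $X_I$ are contractible, the resulting map $H_n(X)\to H_n(Y)$ is induced by the chain map $I\mapsto\sum_{\xi\in P_I}\chi_\xi\cdot(I,\xi)$. Here $\chi_\xi=\sum(-1)^{|p|}$ is the sum over the points of class $\xi$ above the barycentre of $I$. For an $n$-simplex $I$, this is the local degree of $f$ over $(I,\xi)$.

The map $\Sigma^\infty B\C^*_+\to K(\C)$ is multiplicative. It follows that \eqref{eq:assembly} sends $\zeta_0$ to the image of $\sigma(\rho)$, which has weight $n$. It sends $\zeta_j$ to a sum of products of $n-j$ units with elements of $K_j(\Z)\otimes\Q$. The group $K_1(\Z)$ is finite, and $K_j(\Q)^{(j)}=0$ for $j\ge2$ by (K1) and (K2). For $j>0$, the image of $\zeta_j$ thus has only components of weight less than $n$. Taking the part of weight $n$, we conclude from (K2) and (K1) that $\sigma(\rho)=0$. \qed

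Together with Chevalley's theorem and Section \ref{sec:realisation}, this completes the proof of Theorem \ref{thm:main}.

\subsection{Proof of Corollary \ref{cor:tori}}\label{sec:cor}
A generic point $\rho$ of a $\Q$-irreducible variety $Z$ gives an embedding $\Q(Z)\subset\C$. By (K1), we have $\sigma(\rho)=0$ if and only if $\{x_1,\ldots,x_n\}$ is torsion in $K_n^M(\Q(Z))$. The set $\Aug(\Lambda)$ contains the generic points of the components of its closure, so the condition is necessary by Theorem \ref{thm:symbol}.

Conversely, assume that the symbol vanishes at a generic point of each component of $V$. As in the first paragraph of the proof of Lemma \ref{lem:steinberg}, it then vanishes on a dense constructible subset $S\subset V$ defined over $\Q$. Now apply Theorem \ref{thm:main} to $S$. \qed

\section{Subloose tori with prescribed augmentation variety}

We use Murphy's h-principle \cite{Mur} in its relative form; see also \cite[Section 7.7]{CE}. It states that a formal Legendrian embedding which is genuine outside of a compact set is formally isotopic to a loose one, and that formally isotopic loose embeddings are Legendrian isotopic, in both cases with compact support.

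\begin{lem}\label{lem:loose}
Let $\Lambda\subset\R^5$ be a connected loose Legendrian surface, and let $D$ be a critical surgery disc which is loose in the complement of $\Lambda$. Then the result of the surgery along $D$ is loose.
\end{lem}

\begin{proof}
Choose a loose chart $B$ for $\Lambda$. It meets $\Lambda$ in a disc, so a contact isotopy that preserves $\Lambda$ moves it off $\partial D$. The pair $(B,B\cap\Lambda)$ is a smoothly standard pair of balls. Hence a smooth isotopy that preserves $\Lambda$ and is supported near $B$ moves $D$ off $B$. This gives a formal Legendrian disc in the complement of $B\cup\Lambda$, which we make genuine and loose there. The new disc is Legendrian isotopic to $D$ in the complement of $\Lambda$, relative to a collar of the boundary. The two surgeries thus give isotopic Legendrians, and the second one retains the loose chart $B$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:subloose}}
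After a change of basis, no component of $V$ is equal to $\{\lambda=1\}$. By Section \ref{sec:cor}, there is a dense constructible subset $S\subset V\setminus\{\lambda=1\}$, defined over $\Q$, on which the symbol vanishes. By the Steinberg relation, the symbol also vanishes on
$$S'=\{(\lambda,\mu/(1-\lambda));\ (\lambda,\mu)\in S\}.$$
Let $a,b$ be the basis of $H_1(\Lambda_\Cl)$ from Lemma \ref{lem:clifford}, where $a$ is the circle over the cone point. Theorem \ref{thm:main} gives a torus $\Lambda'$ with $\Aug(\Lambda')=S'$ in a basis $\lambda',\mu'$. We choose its framing to be bounding on both circles and to satisfy $\lambda'\cdot\mu'=a\cdot b$.

Form the connected sum $\Lambda'\#\Lambda_\Cl$, and choose a simple curve in the class $a-\lambda'$ which misses the circle over the cone point. Perform a surgery on this curve along a loose disc $D^\flat$, as in Section \ref{sec:critical}. The result is a torus $\Lambda$ with basis $\lambda=\lambda'$, $\mu=\mu'+b$. Equality \eqref{eq:cob} gives $\Aug(\Lambda)=S$. In particular, $\Lambda$ is not loose, and its augmentation variety is $V$.

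It is shown in \cite[Section 7]{DRG} that the circle over the cone point bounds a surgery disc $D_1$, and that the surgery along $D_1$ turns $\Lambda_\Cl$ into the loose sphere. By general position, all of the above modifications take place away from $D_1$. So $D_1$ is also a surgery disc for $\Lambda$, and the order of the surgeries can be exchanged. The surgery on $\Lambda$ along $D_1$ thus gives the sphere that is obtained by a surgery along $D^\flat$ from the connected sum of $\Lambda'$ with the loose sphere. This connected sum is loose, and hence so is the sphere, by Lemma \ref{lem:loose}.

We conclude that $\Lambda$ is subloose. The loose sphere has an exact Lagrangian cap by \cite{EM,EEMS}, and concatenation gives a cap for $\Lambda$. \qed

\section{Further directions}

\subsection{Torsion}
The assumptions on $N$ in Theorem \ref{thm:main} reduce the bordism class in \eqref{eq:bordism} to a rational homology class. For manifolds such as lens spaces, the construction in Section \ref{sec:symbol} is also meaningful integrally. We expect that the torsion in $K_n(\C)$ gives further restrictions in this case.

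\subsection{Reeb chords of positive degree}
Our construction relies on chords of degree zero, and it gives no control on the total number of chords. The lifts of Bohr--Sommerfeld covers of monotone tori, on the other hand, have only chords of positive degree.

\begin{question}
Which of the curves in Corollary \ref{cor:tori} are augmentation varieties of Legendrian tori in $\R^5$ whose Reeb chords all have positive degree?
\end{question}

\end{document}
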